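\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\e}{\mathrm{e}}

\title{Logarithmic Local Computation Algorithms for the\\ General Lov\'asz Local Lemma}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Achlioptas, Gouleakis and Iliopoulos gave a Local Computation Algorithm (LCA) for the Lov\'asz Local Lemma (LLL) under the standard condition with slack. It spends time $n^\beta$ per query, where $\beta$ is traded against the number of queries and the error probability. Polylogarithmic cost was known only under polynomially stronger conditions. We show that on bounded-degree instances the standard condition, and even Shearer's condition with any constant slack, admits a stateless LCA with $O(\log n)$ probes and polylogarithmic time and space. This number of probes is optimal. For degree $\Delta$ and a slack factor of $\Delta^{-\zeta}$, with any constant $\zeta>0$, we give an LCA with $\poly(\Delta)\log n$ probes. Our algorithms answer any number of queries with polynomially small error probability.
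\end{abstract}

\section{Introduction}

The Lov\'asz Local Lemma (LLL)~\cite{EL} guarantees that a set of constraints can be satisfied if each is rarely violated by a random assignment and shares variables with few others. Moser and Tardos~\cite{MT} showed that a satisfying assignment is then found by repeatedly resampling the variables of a violated constraint. A \emph{Local Computation Algorithm} (LCA)~\cite{RTVX} must report the value of any requested variable after reading only a small part of the instance, and all of its answers must agree with one satisfying assignment.

In this paper we show that the LLL condition itself allows such queries to be answered at a cost logarithmic in the number of variables $n$. The obstacle is that a chain of resamplings may travel a distance of order $\log n$, and a ball of that radius has polynomial size. Nor do the resampled constraints split into small, well-separated clusters, as they do under stronger conditions.

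Our algorithm runs the Moser--Tardos algorithm on a table of random values that has been slightly edited. The editing guarantees that the history of every resampling is \emph{thin}, meaning that it expands very slowly when traced backwards. Every long chain of resamplings is then enclosed in a narrow tube, which can be recognized locally. These tubes are unlikely enough to form components of logarithmic size. To answer a query we simulate a few parallel rounds and then finish the work inside one such component.

\subsection{Related work in local computation algorithms}

Suppose that each constraint has at most $k$ variables and each variable lies in at most $d$ constraints. The closest result is that of Achlioptas, Gouleakis and Iliopoulos~\cite{AGI}. They assume that $k,d$ are polylogarithmic and that the LLL condition holds with $\epsilon$-slack and weights $O(n^\lambda)$. With
\[
\zeta=\frac{\log(1/(1-\epsilon))}{\log(kd)},
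\]
they answer $n^\alpha$ queries in time $n^\beta$ each, with error probability $n^{-\gamma}$, whenever $\beta\zeta>\alpha+\gamma+\lambda$. Thus their main theorem needs $\zeta=\Omega(1)$, and it needs $\zeta>1$ to answer all $n$ queries in sublinear time each.

The faster algorithms we know of all need polynomially stronger conditions. Let $p$ bound the violation probabilities and let $g$ be the dependency degree. For constant $g$, Brandt, Grunau and Rozho\v{n}~\cite{BGR} achieve $O(\log n)$ probes when $p\le(\e g)^{-c}$ for a large constant $c$. They also prove that stateless algorithms need $\Omega(\log n)$ probes even when $p\le2^{-g}$. Davies-Peck~\cite{DP} achieves $g^{O(\log\log_{1/p}n)}$ probes, statelessly, when $p\le g^{-10-\Omega(1)}$. The recent $\poly(\log\log n)$-round distributed algorithm of Flin et al.~\cite{FGHMN} assumes $p<g^{-1000}$.

We build on several earlier ideas. Cutting a witness structure where it fails to expand, and leaving its boundary unverified, is due to Davies-Peck~\cite{DP}. Selecting the randomness of an algorithm through an auxiliary LLL instance appears in~\cite{CP,FG,FGHMN}. We solve our auxiliary instance by the freezing method of Beck~\cite{Beck} and Molloy and Reed~\cite{MR}, with a martingale analysis that avoids the pitfalls described in~\cite{GHMN}. We remove state by the methods of~\cite{RV,ARVX}. The main new steps are Lemma~\ref{thin}, by which thinness can be enforced through very unlikely local events, and Lemma~\ref{clusters}, which bounds the components without paying for whole balls around each tube.

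\subsection{Our contributions}

\begin{theorem}[Informal Statement]
Suppose that the LLL condition, or Shearer's condition, holds with $\epsilon$-slack. Then any number of queries can be answered, with error probability $1/\poly(n)$, at the following cost per query.
\begin{enumerate}
\item If $k,d,\epsilon$ are constants: $O(\log n)$ probes and polylogarithmic time and space, with no state. Under the LLL condition with bounded weights, no slack is needed.
\item If $\zeta=\Omega(1)$: $\poly(kd)\log n$ probes.
\item If $\epsilon$ is constant: $2^{\poly(\log kd)}\log n$ probes.
\end{enumerate}
\end{theorem}

The first item matches the lower bound of~\cite{BGR}. The second gives polylogarithmically many probes throughout the range of the main theorem of~\cite{AGI}. In that range the running time is polylogarithmic for the symmetric LLL, and it is $n^{o(1)}$ in general (Corollary~\ref{range}).

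For constant $\epsilon$ and growing degrees one would like $\poly(kd)\log n$ probes. We do not achieve this, as our bound is quasipolynomial in $kd$. Also, we treat only the variable setting with its usual dependency graph, and not the lopsided LLL. We give two families of applications.

\subsubsection{$k$-SAT}

\begin{theorem}\label{sat}
Consider $k$-CNF formulas in which each variable occurs at most $d$ times.
\begin{enumerate}
\item[(a)] If $\e(kd)^{1+\eta}\le2^k$ for a constant $\eta>0$, there is an LCA with time $\poly(kd\log n)$.
\item[(b)] If $k$ is constant and $\e kd\le2^k$, there is a stateless LCA with $O(\log n)$ probes and polylogarithmic time and space.
\end{enumerate}
\end{theorem}

\subsubsection{Hypergraph Coloring}

Dorobisz and Kozik~\cite{DK} consider $k$-uniform hypergraphs in which each edge meets at most $g$ others and $2^{1-\alpha k}(g+1)\e<1$. They ask how large $\alpha$ can be if a $2$-coloring is to be computed in polylogarithmic time per query, and they reach $\alpha$ up to $1/3$. We reach $\alpha=1$.

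\begin{theorem}\label{hyper}
For constant $\alpha<1$ these hypergraphs have a $2$-coloring LCA with time $\poly(kg\log n)$. For $\alpha=1$ and constant $k$ they have a stateless one with $O(\log n)$ probes and polylogarithmic time and space. The latter also holds for hypergraphs with edge sizes between $3$ and a constant, if each vertex lies in at most $d_i$ edges of size $i$ and $\sum_id_i2^{-i/2}\le1/(6\sqrt2)$.
\end{theorem}

For the non-uniform problem,~\cite{AGI} requires slack and answers polylogarithmically many queries in time $n^\beta$ each.

\section{Background}

\subsection{The Lov\'asz Local Lemma}

Let $\mathcal X$ be a set of $n$ independent random variables with joint law $\mu$. Let $c_1,\dots,c_m$ be constraints, where $c_i$ depends on a nonempty set $\mathrm{var}(i)\subseteq\mathcal X$ and is violated with probability $p_i$. The dependency graph $G$ on $[m]$ joins constraints that share a variable, and $\Gamma(i)$ consists of $i$ and its neighbors. Distances are taken in $G$ unless we say otherwise. The \emph{LLL condition with $\epsilon$-slack} asks for weights $\psi_i>0$ such that
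\begin{equation}\label{lll}
p_i\kappa_i\le(1-\epsilon)\psi_i\quad\text{for all }i,\qquad\text{where }\kappa_i=\prod_{j\in\Gamma(i)}(1+\psi_j).
\end{equation}
The case $\epsilon=0$ is the general LLL. We use the following properties of the Moser--Tardos algorithm, started from $\mu$.

\begin{theorem}[\cite{MT,HSS}; see also~\cite{AGI}]\label{mt}
Under~\eqref{lll} the algorithm terminates almost surely, and it resamples $c_i$ at least $t\ge1$ times with probability at most $\psi_i(1-\epsilon)^t$. Any event $E$ holds in its output with probability at most $\mu(E)\prod_j(1+\psi_j)$, where $j$ ranges over the constraints sharing a variable with $E$.
\end{theorem}

For $U\subseteq[m]$ let $Z_U(w)=\sum_I(-1)^{|I|}\prod_{i\in I}w_i$, summed over the independent sets $I\subseteq U$. A vector $w\ge0$ satisfies \emph{Shearer's condition}~\cite{Shearer,SS} if $Z_U(w)>0$ for all $U$. This property is preserved when coordinates decrease. An instance satisfies Shearer's condition \emph{with $\epsilon$-slack} if the vector $p/(1-\epsilon)$ satisfies it.

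A \emph{word} is a finite sequence of labels from $[m]$, and its positions are called \emph{steps}. The \emph{predecessors} of a step labeled $i$ are all the earlier steps with labels in $\Gamma(i)$. A \emph{backward path} moves repeatedly from a step to one of its predecessors. Suppose that every step is reachable by a backward path from the last step, the \emph{root}. The labeled digraph of the predecessor relation, up to isomorphism, is then a \emph{witness DAG}~\cite{HH}. Its $w$-weight is the product of $w$ over the labels of its steps. Let $W_i(w)$ be the total weight of the witness DAGs with root label $i$. Let $K_i(w)$ be the same sum with the factor of the root omitted, so that $W_i=w_iK_i$.

\begin{theorem}[\cite{Viennot,KS}]\label{heaps}
The identity $K_i=Z_{[m]\setminus\Gamma(i)}/Z_{[m]}$ holds for formal power series, and at every $w$ satisfying Shearer's condition. If~\eqref{lll} holds, then $w=p/(1-\epsilon)$ satisfies Shearer's condition and $W_i(w)\le\psi_i$.
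\end{theorem}

Throughout, $\rho=\sqrt{1-\epsilon}$ and $\bar p=p/\rho$. We record some standard consequences.

\begin{lemma}\label{dags}
Assume Shearer's condition with $\epsilon$-slack, where $0<\epsilon<1$.
\begin{enumerate}
\item[(i)] $W_i(\bar p)\le2/\epsilon$ and $K_i(\bar p)\le(2/\epsilon)^{|\Gamma(i)|}$. Under~\eqref{lll}, also $K_i(\bar p)\le\kappa_i^{\rho}$.
\item[(ii)] Among witness DAGs with $V$ steps, the total weight of those containing the label $j$ is at most $V$ times the total weight of those with root label $j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $w=p/(1-\epsilon)$. The identity $Z_{[m]}=Z_{[m]\setminus\{i\}}-w_iZ_{[m]\setminus\Gamma(i)}$ gives
\[
1+W_i(w)=\frac{Z_{[m]\setminus\{i\}}}{Z_{[m]}}=\frac1{1-y},\qquad\text{where }y=\frac{w_iZ_{[m]\setminus\Gamma(i)}}{Z_{[m]\setminus\{i\}}}<1.
\]
Multiplying $w_i$ alone by $\rho$ multiplies $y$ by $\rho$, and $W_i$ is monotone. Hence $1+W_i(\bar p)\le1/(1-\rho y)$. This is at most $1/(1-\rho)\le2/\epsilon$. Under~\eqref{lll} it is also at most $(1-y)^{-\rho}\le(1+\psi_i)^\rho$. Deleting the vertices of $\Gamma(i)$ one at a time writes $K_i$ as a product of factors $1+W_j$, $j\in\Gamma(i)$, each computed in an induced subgraph. Passing to an induced subgraph only decreases $W_j$, so (i) follows.

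Formally, $W_i=-w_i\,\partial_i\log Z_{[m]}$. So, among the witness DAGs with a given multiset of labels, the number with root label $i$ is proportional to the multiplicity of $i$. This gives (ii).
\end{proof}

\subsection{Local Computation Algorithms}

An LCA receives a sequence of variables and answers each with a value. It has \emph{error probability} $\delta$ if, with probability at least $1-\delta$, all its answers agree with one satisfying assignment. A \emph{probe} reads one constraint, or the list of constraints containing one variable. Probes and RAM time are counted per query, in the worst case. As in~\cite{RTVX,AGI}, an LCA may keep information between queries. It is \emph{stateless} if it keeps only its random seed, which is counted in its space.

\section{Statement of Results}

\paragraph{The Setting.}
Each constraint has at most $k$ variables, and each variable lies in at least one and at most $d$ constraints. Thus $|\Gamma(i)|\le kd$ and $m\le nd$. We call $\max_iK_i(\bar p)$ the \emph{load} of the instance. By Lemma~\ref{dags} it is always at most $(2/\epsilon)^{kd}$. Under~\eqref{lll} it is at most $\max_i\kappa_i$, which is at most $\e$ for the symmetric LLL.

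\paragraph{Assumptions.}
Each variable is a function of $b$ fair bits, and a constraint can be evaluated in time $\poly(kb)$. The parameter $b$ affects only time and space. Other finite distributions can be rounded to this form at an arbitrarily small cost in slack. The algorithm knows the parameters in the theorem, and $n$ is sufficiently large.

\begin{theorem}\label{main}
Assume Shearer's condition with $\epsilon$-slack, $0<\epsilon<1$, which holds in particular under~\eqref{lll}. Let $\kappa$ be an upper bound on the load, let $\Delta\ge\max\{kd,2/\epsilon\}$, and put
\[
L=\left\lceil\frac{\log\Delta}{\log(1/(1-\epsilon))}\right\rceil,\qquad\Lambda=L^2\log(2L).
\]
For every constant $\gamma>0$ the following LCAs exist. Each answers any number of queries with error probability at most $n^{-\gamma}$.
\begin{enumerate}
\item[(a)] An LCA with $\Delta^{O(\Lambda)}\log n$ probes and time $(\Delta\kappa)^{O(\Lambda^2)}\poly(b\log n)$. It keeps at most $\Delta^{O(1)}bn$ words between queries.
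\item[(b)] For constant $k,d,\epsilon$, a stateless LCA with $O(\log n)$ probes and $\poly(b\log n)$ time and space.
\item[(c)] For $\Delta\ge\log n$, a stateless LCA with $\Delta^{O(L^2\log(L\log n))}$ probes.
\end{enumerate}
\end{theorem}

For degrees at least $\log n$, part (c) extends the bound $\Delta^{O(\log\log n)}$ of~\cite{DP} to every constant $\zeta>0$. The next two corollaries are proved in the appendix.

\begin{corollary}\label{noslack}
If~\eqref{lll} holds with $\epsilon=0$, and $k$, $d$ and $\max_i\psi_i$ are bounded by constants, then the conclusion of Theorem~\ref{main}(b) holds.
\end{corollary}

\begin{corollary}\label{range}
Let $k,d,b$ be polylogarithmic, with $kd\ge2$, and let~\eqref{lll} hold with $\zeta\ge\zeta_0$ for a constant $\zeta_0>0$. Then there is an LCA with polylogarithmically many probes, whose time is also polylogarithmic if the load is. For any load, if the weights are given with the constraints and are $O(n^\lambda)$ for a constant $\lambda$, there is an LCA with time $\exp(O(\log^{1-c}n))$, where $c=\min\{1/2,\zeta_0/4\}$.
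\end{corollary}

\section{Our Algorithm}

We may assume that $\Delta$ exceeds a large constant, since enlarging it to that constant changes $L$ by a constant factor. We may also assume that $\kappa\le\Delta^\Delta$. Let $h=44L$, and let $R$ be the least positive even integer with $(1+1/h)^{R/2}\ge640LR$. Then $R=O(L\log(2L))$. Put
\[
T=s=640LR,\qquad S=s+\lceil8L\log_\Delta\kappa\rceil,\qquad M=sS,\qquad D=\Delta^{4R+1},\qquad\theta=D^{-3}.
\]
The parameters $s$ and $T$ will differ only in the proof of part (c). We have $T=O(\Lambda)$ and $L=O(\Delta\log\Delta)$, and
\begin{equation}\label{params}
(1+1/h)^{R/2}\ge s\ge T,\qquad M\le\Delta^9,\qquad\rho\le\Delta^{-1/(2L)}.
\end{equation}

\subsection{Tables and Fragments}

A \emph{table} gives each variable $x$ a column of values $X(x,0),\dots,X(x,2M-1)$, each encoded by $b$ bits. We write $\Pr_0$ for probability over a uniformly random table. In a word, a step labeled $i$ \emph{reads}, for each $x\in\mathrm{var}(i)$, the entry $X(x,t)$, where $t$ is the number of earlier steps whose constraint contains $x$. Distinct steps read distinct entries. The step is \emph{valid} if these entries exist and violate $c_i$. An \emph{execution} is a word whose steps are all valid. It describes a partial run of the Moser--Tardos algorithm, in which resampling a variable advances it along its column.

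The entries read by a step are determined by its label and those of its predecessors. Part of an execution can therefore be verified without knowing its whole history.

\begin{definition}
A \emph{fragment} is a word with a nonempty set $U$ of steps, its \emph{core}. Every step of $U$ must be reachable, by a backward path within $U$, from the last step of $U$, its \emph{root}. In a \emph{closed} fragment all core steps are \emph{checked}; in an \emph{open} fragment all but the root are. Steps outside $U$ are \emph{holes}, and a checked step is \emph{exposed} if one of its predecessors is a hole. We require that:
\begin{enumerate}
\item every hole is a predecessor of a checked step;
\item the number of holes plus the number of exposed steps is at most $|U|/h$;
\item the \emph{size} $|U|$ is at most $M$, and is at least $S$ if the fragment is open.
\end{enumerate}
The fragment \emph{holds} in a table if all its checked steps are valid.
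\end{definition}

Let $E_i$ be the event that some fragment holds that has size at least $s$, root label $i$, and all labels within distance $2R$ of $i$. A table is \emph{good} if no $E_i$ occurs. The \emph{scope} of $i$ is the set of bits in the columns of the variables of all constraints within distance $2R$ of $i$. These bits determine $E_i$. Let $H$ be the graph on $[m]$ joining indices at distance at most $4R+1$. Its closed neighborhoods have size at most $D$, and distinct non-adjacent indices have disjoint scopes.

A \emph{walk} is a sequence of labels $i_1,i_2,\dots$ with $i_{t+1}\in\Gamma(i_t)$. A closed fragment \emph{certifies} a walk with $t$ terms if it holds, has size at least $t$, has every label of the walk in its core, and has all its labels within distance $R$ of the walk. These fragments are the tubes of the introduction. A walk is \emph{live} if each of its nonempty contiguous subwalks is certified. An index is \emph{flagged} if it starts a live walk with $T$ terms. This can be decided from the constraints within distance $T+R$ and their columns.

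\subsection{The Global Process}

A \emph{sweep} visits each index of $[m]$ once, in an arbitrary order.

\paragraph{Stage 1: building a good table.}
Initially no bit is revealed and no index is \emph{frozen}. Perform a sweep. A visit to $i$ goes through the unrevealed bits in its scope. If the current bit is in the scope of no frozen index, it is \emph{revealed} by a fair coin toss, and every $j$ whose scope contains it is then tested. Let $P_j$ be the $\Pr_0$-probability of $E_j$ given the revealed bits. The test estimates $P_j$ by sampling, and freezes $j$ permanently if the estimate is at least $3\theta/4$.

An index is \emph{deferred} if, after the sweep, it is frozen or adjacent in $H$ to a frozen index. For each component $C$ of the deferred indices in $H$, we \emph{complete} $C$ as follows. Keeping the revealed bits fixed, we run the Moser--Tardos algorithm on the other bits in the scopes of $C$, so as to avoid the events $E_j$, $j\in C$.

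\paragraph{Stage 2: parallel rounds.}
Let $\sigma_0$ be row $0$ of the table. Round $t=1,\dots,T$ is a sweep. It selects $i$ if $\sigma_{t-1}$ violates $c_i$ and no neighbor of $i$ has yet been selected in this round. Advancing the variables of the selected constraints gives $\sigma_t$.

\paragraph{Stage 3: finishing.}
In each component of the flagged indices in $G$, start from $\sigma_T$. Repeatedly advance the variables of the violated constraint of least index in that component, until there is none.

\subsection{Answering a Query}\label{query}

The LCA of part (a) performs visits and completions only when it needs them, and stores their outcomes. Each sweep is thus ordered by the times at which its visits are needed. On query $x$ it does the following.
\begin{enumerate}
\item By a graph search, find the flagged component $K$, if any, that includes a constraint containing $x$. There is at most one. Let $K^+$ consist of $K$ and the constraints containing $x$.
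\item For $t=1,\dots,T$, perform the outstanding visits of round $t$ within distance $T-t+1$ of $K^+$. This determines $\sigma_T$ on the variables of $K^+$.
\item Run Stage 3 on $K$ and output the value of $x$.
\end{enumerate}
Whenever the columns of a constraint $i$ are needed, we perform the outstanding Stage 1 visits to $i$ and its neighbors in $H$. After an index has been visited, no further bit of its scope is ever revealed, so whether it is frozen is settled. We therefore learn whether $i$ is deferred. If it is not, its whole scope has been revealed. If it is, we explore its deferred component in the same way and complete it.

The algorithm aborts if it is about to exceed the bounds of the theorem.

\section{Proof of Theorem~\ref{main}}

Let $\ell=\lceil\log_2(5D^5m^2n^\gamma)\rceil$ and $\delta=D^5m2^{-\ell}\le n^{-\gamma}/(5m)$. Note that $\ell=O(R\log\Delta+\log n)$. We use the standard fact that an $m$-vertex graph of maximum degree at most $g\ge1$ has at most $m(\e g)^u$ connected sets of $u$ vertices.

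\subsection{Bounding the Probability of Fragments}

In sums over fragments we identify two fragments if both are open or both are closed, their cores give the same witness DAG, and corresponding checked steps read the same entries. Identified fragments hold in the same tables.

\begin{lemma}\label{count}
The sum of $\Pr_0[F\text{ holds}]$ over the closed fragments $F$ of size $V$ whose core contains a given label is at most $V\Delta^{1-V/(4L)}$. Moreover, $\Pr_0[E_i]\le\Delta^{11-s/(8L)}\le D^{-13}$.
\end{lemma}

\begin{proof}
Fix the witness DAG of the core and whether the fragment is open. The entries read by the checked steps are then determined by the list, in word order, of the exposed steps and the labels of the holes. This list has at most $V/h$ items. Each item is one of $V$ core steps or one of at most $V\Delta$ labels. So the number of fragments is at most
\[
(1+V+V\Delta)^{V/h}\le\Delta^{11V/h}=\Delta^{V/(4L)}.
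\]
Each holds with probability equal to the product of $p$ over its checked steps. By Lemma~\ref{dags}(i) and~\eqref{params}, the closed fragments of size $V$ with root label $i$ contribute at most
\[
\Delta^{V/(4L)}\rho^VW_i(\bar p)\le\Delta^{1-V/(4L)}.
\]
The same count, with Lemma~\ref{dags}(ii), gives the first claim.

The open fragments of size $V$ with root label $i$ contribute at most $\Delta^{V/(4L)}\rho^{V-1}\kappa\le\Delta^{1-V/(8L)}$, because $V\ge S$ implies $\kappa\le\Delta^{V/(8L)}$. Summing over $s\le V\le M$ gives $\Pr_0[E_i]\le2M\Delta^{1-s/(8L)}\le\Delta^{11-s/(8L)}$. Finally, $s/(8L)-11\ge80R-11\ge13(4R+1)$.
\end{proof}

\subsection{Bounding the Growth of Executions}

This subsection is deterministic. For a set $A$ of steps of an execution, let $B(A,r)$ be the set of steps reachable from $A$ by backward paths of at most $r$ moves. A step $u$ is \emph{thin} if $|B(\{u\},R)|\le s$.

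\begin{lemma}\label{enclose}
Let $A$ be a nonempty set of thin steps. There is $1\le r<R$ such that $U=B(A,r)$ has the following properties. First, $|U|\le s|A|$. Second, the predecessors of steps of $U$ that lie outside $U$, together with the steps of $U$ that have such a predecessor, number at most $|U|/h$.
\end{lemma}

\begin{proof}
We have $|B(A,R)|\le s|A|\le(1+1/h)^{R/2}|A|$. So some $r\in\{1,3,\dots,R-1\}$ satisfies $|B(A,r+1)|\le(1+1/h)|B(A,r-1)|$. All the steps being counted lie in $B(A,r+1)\setminus B(A,r-1)$.
\end{proof}

We will form fragments by keeping only $U$ and its outside predecessors, which become the holes. Every step of $U$ retains all its predecessors, so it reads the same entries and remains valid.

\begin{lemma}\label{thin}
In a good table, every step of every execution is thin.
\end{lemma}

\begin{proof}
Otherwise let $u$ be the first step that is not thin, and let $i$ be its label. Let $A_0$ consist of the first $\min\{S,|B(\{u\},R)|\}\ge s$ steps of a backward breadth-first search from $u$. The steps of $A=A_0\setminus\{u\}$ come before $u$, so they are thin. Take $U$ from Lemma~\ref{enclose}. Use $U\cup\{u\}$ as the core and the outside predecessors of $U$ as the holes. Every core step is reachable from $u$ within the core. The size lies between $|A_0|$ and $1+s(S-1)\le M$, and all labels are within distance $2R$ of $i$.

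If $|A_0|=S$, this is an open fragment that holds. Otherwise $A_0=B(\{u\},R)$ contains every predecessor of $u$. Then $u$ remains valid and is not exposed, so we have a closed fragment that holds. In both cases $E_i$ occurs, a contradiction.
\end{proof}

\begin{lemma}\label{correct}
If the table is good, Stages 2 and 3 advance each variable at most $s$ times and end in a satisfying assignment.
\end{lemma}

\begin{proof}
In an execution, the last step involving a variable has all the other such steps as predecessors. By Lemma~\ref{thin} there are at most $s<2M$ of them in all. So no column runs out, and any currently violated constraint can be appended to an execution. List the rounds of Stage 2, and then the runs of Stage 3 one component after another. This gives an execution, since constraints selected in one round share no variables, and neither do different flagged components. In particular, Stage 3 terminates.

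Each round selects a maximal independent set of violated constraints. Hence every step of round $t\ge2$ has a predecessor in round $t-1$: otherwise its constraint was already violated at the start of round $t-1$, contradicting maximality. Likewise, in any execution extending Stage 2, every later step has a predecessor in round $T$ or after it. So every later step starts a backward path with $T$ steps.

Apply Lemma~\ref{enclose} to a contiguous segment $A$ of this path. The resulting $U$ is the core of a closed fragment of size at most $sT\le M$, which certifies the labels of the segment. Thus the path gives a live walk, and the label of every later step is flagged. A constraint violated after Stage 3 could be appended to the execution, so it would be flagged. But Stage 3 leaves all flagged constraints satisfied.
\end{proof}

\subsection{Bounding the Bias and the Cost of the Table}

Call a test of $j$ \emph{wrong} if it freezes $j$ when $P_j<\theta/2$, or fails to freeze $j$ when $P_j\ge\theta$. There are at most $2MbnD$ tests. With $O(\theta^{-1}\log(MbnD/\delta))$ samples per test, the Chernoff bound shows that none is wrong, except with probability $\delta$.

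From now on we analyze the idealized process in which wrong verdicts are corrected, nothing aborts, and every variable is eventually queried. The order of the visits may depend on all earlier outcomes.

\begin{lemma}\label{bias}
Stage 1 produces a good table. Except with probability $\delta$, no $E_j$ is resampled more than $\ell$ times. Every event $E$ determined by $v$ columns holds in the resulting table with probability at most $\e^{8v/D^2}\Pr_0[E]$.
\end{lemma}

\begin{proof}
While $j$ is not frozen, $P_j<\theta$. Revealing one bit at most doubles $P_j$, and $P_j$ does not change after $j$ is frozen. So $P_j<2\theta$ at all times. If $j$ is not deferred, its whole scope is revealed, and so $P_j=0$.

A bit left unrevealed lies in the scope of a frozen index. Hence all the indices whose scopes contain it belong to one deferred component. Within a component, the conditioned events satisfy~\eqref{lll} with weights $8\theta$ and slack $1/2$, because $2\theta(1+8\theta)^D\le4\theta$. Theorem~\ref{mt} gives the first two claims.

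Let $J$ be the set of indices whose scopes meet the $v$ columns, so that $|J|\le vD$. At any moment let $f$ be the $\Pr_0$-probability of $E$ given all bits assigned so far. Let $a$ be the number of indices of $J$ that are not in a completed component. We claim that $f(1+8\theta)^a$ is a supermartingale.

Revealing a bit preserves the expectation of $f$. When a component $C$ is completed, the new value $f'$ is a nonnegative function of the newly assigned bits in the $v$ columns, and its mean over uniform bits is $f$. Apply Theorem~\ref{mt} to the events $\{f'>z\}$ and integrate over $z$. This bounds the conditional expectation of $f'$ by $f(1+8\theta)^{|J\cap C|}$, while $a$ drops by $|J\cap C|$. The claim follows. The supermartingale starts at no more than $(1+8\theta)^{vD}\Pr_0[E]$ and ends at no less than the indicator of $E$.
\end{proof}

Write $H^r$ for the graph joining indices at distance at most $r$ in $H$. For $Y\subseteq[m]$, let $\overline Y$ be the union of $Y$ with the deferred components that meet it.

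\begin{lemma}\label{deferred}
Except with probability $\delta$, every set $Y$ that is connected in $H^2$ satisfies $|\overline Y|\le2D^2\max\{|Y|,\ell\}$.
\end{lemma}

\begin{proof}
Let $J$ be independent in $H$. Each revealed bit affects at most one factor of $\prod_{j\in J}P_j$, so this product is a martingale. It ends at no less than $(\theta/2)^{|J|}$ if all of $J$ is frozen. By Lemma~\ref{count}, this has probability at most $(2D^{-10})^{|J|}$.

In the rest of this proof distances are taken in $H$. Given $Y$, let $y=\max\{|Y|,\ell\}$. Grow an independent set $J$ of frozen indices, each within distance $4$ of $Y$ or of an earlier member, until no index can be added.

Every deferred index in $\overline Y$ is then within distance $2$ of $J$. Otherwise, follow a path of deferred indices from $Y$ to the first counterexample on it. That index is within distance $3$ of $Y\cup J$, and the frozen index responsible for deferring it could be added to $J$.

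Hence $|\overline Y|>2D^2y$ forces $|J|>y$. In that case $Y$ and the first $y$ members of $J$ form a set that is connected in $H^4$, has size at most $2y$, and contains $y$ independent frozen indices. The probability that such a set exists for some $y\ge\ell$ is at most
\[
\sum_{y\ge\ell}2m(2\e D^4)^{2y}(2D^{-10})^y\le2m\sum_{y\ge\ell}4^{-y}\le\delta.\qedhere
\]
\end{proof}

\subsection{Bounding the Size of Flagged Components}

A flagged index is witnessed by a fragment of size at least $T$, which gains a factor of about $\Delta^{-T/(4L)}$ in probability. This cannot pay for the $\Delta^{\Theta(T)}$ indices whose witnesses may overlap it, so the usual shattering argument fails. Instead we join distant witnesses by parts of other live walks. These parts are certified too, so only gaps of length $O(R)$ have to be paid for.

\begin{lemma}\label{clusters}
Except with probability $\delta$, every flagged component has at most $\Delta^{2T}\ell$ indices.
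\end{lemma}

\begin{proof}
Suppose that a flagged component $K$ is larger. For each $v\in K$ fix a live walk $\pi_v$ with $T$ terms that starts at $v$. Let $r=2R+1$. We construct certified walks, called \emph{pieces}, such that:
\begin{enumerate}
\item[(i)] any two pieces are at distance greater than $r$;
\item[(ii)] each piece but the first is within distance $2r+1$ of an earlier piece;
\item[(iii)] at least half of the pieces are \emph{long}, meaning that they have $T$ terms.
\end{enumerate}
Start with any $\pi_v$. Suppose that there are fewer than $\ell$ pieces, and let $Q$ be the set of their labels. Call $v\in K$ \emph{tied} if $\pi_v$ comes within distance $r$ of $Q$. The start of the first piece is tied, and at most $\ell T\Delta^{r+T}<|K|$ indices are tied. So $K$ has adjacent indices $v,v'$ with $v$ tied and $v'$ not tied.

Let $z$ be the first position on $\pi_v$ within distance $r$ of $Q$. Let $a\le z$ be the last position, up to $z$, within distance $r$ of $\pi_{v'}$. It exists because $v$ is adjacent to $v'$. The part of $\pi_v$ strictly between $a$ and $z$ is at distance greater than $r$ from both $Q$ and $\pi_{v'}$. If this part is nonempty, it is certified and lies within distance $r+1$ of both, and we add it as a piece. If it is empty, $\pi_{v'}$ is within distance $2r+1$ of $Q$. In either case we then add the long piece $\pi_{v'}$. Properties (i)--(iii) are preserved, and we stop with $t\in\{\ell,\ell+1\}$ pieces.

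Choose a certifying fragment for each piece. By (i), labels of different fragments are at distance at least $2$, so the fragments involve disjoint sets of variables and are independent under $\Pr_0$. Each depends on at most $M\Delta\le\Delta^{10}$ columns. By Lemma~\ref{bias}, any fixed such family holds with probability at most $2^t\prod_F\Pr_0[F\text{ holds}]$.

We now sum over these families. By (ii), the fragments can be arranged in a rooted tree in which each core has a label within distance $4R+3$ of its parent's core. There are at most $4^t$ shapes for the tree, $2^t$ choices for the set of long pieces, and $m$ choices for a label in the first core. Given a parent, there are at most $M\Delta^{4R+3}$ choices for the nearby label in a child's core. By Lemma~\ref{count}, the closed fragments containing a given label have total probability at most $M^2\Delta$, and those of size at least $T$ have total probability at most $M^2\Delta^{1-T/(4L)}$. Summing from the leaves to the root and using (iii), the probability that some family holds is at most
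\[
m\left(16M^3\Delta^{4R+4}\right)^t\Delta^{-tT/(8L)}\le m\left(16\Delta^{31-76R}\right)^t\le m2^{-t}.
\]
The two values of $t$ together contribute at most $\delta$.
\end{proof}

\subsection{Concluding the Proof}

\paragraph{Part (a).}
Except with probability $4\delta$, no test is wrong and the conclusions of Lemmas~\ref{bias}, \ref{deferred} and~\ref{clusters} hold. By Lemma~\ref{correct}, all answers then agree with one satisfying assignment. It remains to bound the cost of a query in this case.

The set $K^+$ is connected and has size at most $\Delta+\Delta^{2T}\ell$. The query needs only the columns of the set $Y$ of constraints within distance $T+R+1$ of $K^+$. This set is connected and has size $\Delta^{O(T)}\ell$. By Lemma~\ref{deferred}, the same bound holds for $\overline Y$. All visits, tests and completions examine only constraints within distance $O(R)$ of $\overline Y$. So the number of probes is $\Delta^{O(T)}\ell=\Delta^{O(\Lambda)}\log n$.

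A fragment has at most $2M$ steps, and its labels form a connected set. Since $M\le\Delta^9$, the fragments containing a given label can be enumerated in time $(2M\Delta)^{O(M)}=\Delta^{O(M)}$. So evaluating an event $E_j$, or deciding whether an index is flagged, takes time $\Delta^{O(M)}\poly(b\log n)$. A query does this $\Delta^{O(T)}\poly(b\log n)$ times, and the remaining work obeys the same overall bound. Since $M=O(\Lambda^2(1+\log_\Delta\kappa))$, the time bound follows. Between queries we store $O(Mb)$ words per variable and $O(T)$ words per constraint.

\paragraph{Part (b).}
Here all parameters except $n,m,b,\ell$ are constants. Let $N$ be a power of two with $(8\e D^2)^2\le N\le D^5$. Give each index an independent uniform \emph{level} in $[N]$, and run every sweep in order of level, breaking ties by index. Each revealed bit, each test and each completion takes its coins from its own place in a shared random string. A completion is identified by its least index, and always resamples the occurring event of least index. The global process is now a function of the random string, and all the lemmas above apply to it.

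The probability that some set of $u\ge\ell$ indices, connected in $H^2$, has at least half its members at one level is at most
\[
\sum_{u\ge\ell}Nm(\e D^2)^u2^uN^{-u/2}\le Nm\sum_{u\ge\ell}4^{-u}\le\delta.
\]
Suppose that there is no such set. Given a set $Y$ connected in $H^2$, go through the levels $j=N,\dots,1$. At level $j$, add all indices reachable in $H^2$ from the current set through indices of level $j$. Each level at most doubles the maximum of $\ell$ and the current size. The final set $Y^*$ is connected in $H^2$, has size at most $2^N\max\{|Y|,\ell\}$, and contains every earlier $H^2$-neighbor of each of its members.

Within a sweep, a visit reads only what was written by earlier visits to its $H^2$-neighbors. So replaying the visits to $Y^*$ in order reproduces their outcomes in the global process. We answer a query as in Section~\ref{query}, replaying visits and completions instead of storing them. The set examined arises from $K^+$ by a constant number of operations, each of which takes a neighborhood, passes from $Y$ to $Y^*$, or passes from $Y$ to $\overline Y$. It therefore has size $O(\ell)=O(\log n)$. The time is at most some $\tau=\poly(b\log n)$, and the failure probability is at most $5\delta\le n^{-\gamma}/m$.

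Finally, replace the random string by a $k\tau$-wise independent one. Such a string has a seed of $\poly(b\log n)$ bits, from which each position can be computed in $\poly(b\log n)$ time. Each query is cut off after $\tau$ steps, so the queries for the variables of one constraint read at most $k\tau$ bits. The probability that they abort or violate that constraint is thus unchanged, and is at most $n^{-\gamma}/m$. A union bound over the constraints completes the proof.

\paragraph{Part (c).}
Keep $T=640LR$, but set $s=T+\lceil8L(\gamma+2)\log_2n\rceil$, and let $R$ be the least positive even integer with $(1+1/h)^{R/2}\ge s$. Then $R=O(L\log(L\log n))$, and~\eqref{params} still holds because $\Delta\ge\log n$. Lemma~\ref{count} now gives $\Pr_0[E_i]\le\Delta^{-1}n^{-\gamma-2}$. So a uniformly random table is good except with probability $n^{-\gamma-1}$, and we use it in place of Stage 1. The proof of Lemma~\ref{clusters} applies to this table, with no need for Lemma~\ref{bias}.

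Lemma~\ref{correct} requires only that each round select some maximal independent set of the violated constraints. Ghaffari~\cite{Ghaffari} gives a stateless LCA for maximal independent set with $\poly(\Delta)\log n$ probes and error probability $1/\poly(n)$. Use an independent copy of it in each round. A probe to the graph of violated constraints in round $t$ takes $t\,\poly(\Delta)$ calls to earlier rounds. So one value of $\sigma_T$ costs $\Delta^{O(T)}$ probes. Exploring and finishing a flagged component multiplies this by $\Delta^{O(T)}\ell$. The total is $\Delta^{O(T)}$, as claimed.\qed

\appendix
\section{Proofs for our Applications}

\paragraph{Proof of Theorems~\ref{sat} and~\ref{hyper}.}
Use the uniform measure, so that $b=1$. Suppose that $|\Gamma(i)|\le u$ and $p_i\le p$ for all $i$. Then the weights $\psi_i=1/u$ give $\kappa_i\le\e$, and they give~\eqref{lll} with $1-\epsilon=pu(1+1/u)^u<\e pu$.

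For $k$-SAT take $p=2^{-k}$ and $u=kd$. In case (a) we get $1-\epsilon\le(kd)^{-\eta}$, so $L=O(1)$. In case (b) the slack is a positive constant.

For uniform hypergraphs take $p=2^{1-k}$ and $u=g+1$, and note that $d\le g+1\le2^k$. If $\alpha<1$, then $1-\epsilon\le2^{-(1-\alpha)k}$, so $L=O(1)$. If $\alpha=1$ and $k$ is constant, the slack is a positive constant. Theorem~\ref{main} applies in all four cases.

For non-uniform hypergraphs, give each edge $f$ the value $x_f=2^{-(|f|-1)/2}\le1/2$. We have $1-x\ge4^{-x}$ on $[0,1/2]$. So the product of $1-x_{f'}$ over the other edges $f'$ meeting $f$ is at least $4^{-|f|/6}$, which is at least $x_f$ because $|f|\ge3$. Since $p_f=x_f^2$, condition~\eqref{lll} holds with $\epsilon=0$ and $\psi_f=x_f/(1-x_f)\le1$. The hypothesis also bounds the degrees, so Corollary~\ref{noslack} applies.\qed

\section{Dispensing with Slack and with Small Load}

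\paragraph{Proof of Corollary~\ref{noslack}.}
Harvey and Vondr\'ak~\cite{HV} observed that the LLL condition leaves some slack in Shearer's condition. We need a bound on this slack that is independent of the size of the instance. Let $\psi_i\le\Psi$ for all $i$, and put $C=2kd(1+\Psi)$ and $\xi=C^{-2}$. By Theorem~\ref{main}(b), it suffices to show that $w=(1+\xi)p$ satisfies Shearer's condition.

Put $x_i=\psi_i/(1+\psi_i)$, so that $p_i\le x_i\prod_{j\in\Gamma(i)\setminus\{i\}}(1-x_j)$. For $i\in U$ let $y_i^U=1-Z_U(w)/Z_{U\setminus\{i\}}(w)$. We prove by induction on $|U|$ that
\begin{equation}\label{induction}
y_i^U\le x_i\prod_{j\in\Gamma(i)\setminus U}(1-x_j)+\xi\min\{1,Cx_i\}.
\end{equation}
The right side is less than $1$, so this also gives $Z_U(w)>0$.

Deleting the neighbors $j$ of $i$ in $U$ one at a time gives $y_i^U=w_i\prod_j(1-y_j)^{-1}$, where $y_j=y_j^{U_j}$ for sets $U_j\subseteq U\setminus\{i\}$. So $y_i^U$ is at most the first term of~\eqref{induction} multiplied by
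\[
\Pi=(1+\xi)\prod_j\frac{1-x_j}{1-y_j}.
\]
By induction, $y_j\le x_j(1-x_i)+\xi\min\{1,Cx_j\}$. If $x_i\ge1/C$, then $y_j\le x_j$, so $\Pi\le1+\xi$. If $x_i<1/C$, then $y_j\le x_j+\xi$, so $\Pi\le(1-\xi(1+\Psi))^{-kd}\le1+C\xi$. In both cases~\eqref{induction} follows.\qed

\paragraph{Proof of Corollary~\ref{range}.}
Here $\epsilon\ge1-2^{-\zeta_0}$, so we can take $\Delta=O(kd)$ and $L=O(1)$. Theorem~\ref{main}(a) gives the first claim, with time $\poly(\kappa\log n)$. If $kd\le\sqrt{\log n}$, the second claim follows by taking $\kappa=(2/\epsilon)^{kd}$.

Otherwise $\rho\le(\log n)^{-\zeta_0/4}$. Let $C=2(\lambda+\gamma+3)/\epsilon$, and ignore every constraint with $\kappa_i>n^C$. Such constraints can be recognized locally. By Lemma~\ref{dags}, the remaining instance has load at most $n^{C\rho}$. So Theorem~\ref{main}(a), applied with $\gamma+1$, solves it in the stated time. Variables left in no constraint receive a fresh column and take its first entry.

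Suppose that the final assignment violates an ignored constraint $c_i$. Append a step labeled $i$ to the execution, and keep the steps reachable backwards from it. They form a witness DAG of the original instance, and all of them are valid. A witness DAG with $V$ steps involves at most $kV$ columns, and $\e^{8k/D^2}\le1+\epsilon/2\le1/\rho$. So, by Lemma~\ref{bias}, the probability that all its steps are valid is at most its $\bar p$-weight. Hence $c_i$ is violated with probability at most
\[
W_i(\bar p)=\bar p_iK_i(\bar p)\le\psi_i\kappa_i^{\rho-1}\le\psi_in^{-C\epsilon/2}=O(n^{-\gamma-3}).
\]
A union bound over the at most $n^2$ constraints completes the proof.\qed

\end{document}
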